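\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}

\title{The sharp threshold for global stability of nonlinear wave equations with non-localized initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

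\begin{document}
\maketitle

\begin{abstract}
We study symmetric quasilinear wave systems on $\R^{3+1}$ satisfying the classical null condition. We prove that the trivial solution is globally stable under perturbations whose gradient is small in $H^{16}\cap W^{10,3/2}$, a norm with no weights. The exponent $3/2$ is optimal: we construct a system whose solutions break down for data arbitrarily small in $W^{s,p}$, for every $s$ and every $p>3/2$, and in particular in $H^s$. For data localized around $N$ points at mutual distance at least one, an amplitude $cN^{-2/3}\log N$ suffices, whatever the configuration, and this order is also optimal. This proves a conjecture of Anderson and Pasqualotto in sharp quantitative form.
\end{abstract}

\section{Introduction}

\subsection{Formulation of the problem and historical remarks}

We consider the following system for $\phi:\R^{3+1}\to\R^M$:
\begin{equation}\label{eq}
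\Box\phi^A+\sum_{B,C}F^A_{BC}(d\phi^B,d^2\phi^C)=\sum_{B,C}G^A_{BC}(d\phi^B,d\phi^C),
\qquad(\phi,\p_t\phi)|_{t=0}=(\phi_0,\phi_1).
\end{equation}
Here $\Box=-\p_t^2+\Delta$, and $F(d\psi,d^2\chi)=F^{\gamma\alpha\beta}\p_\gamma\psi\,\p_\alpha\p_\beta\chi$ with $F^{\gamma\alpha\beta}=F^{\gamma\beta\alpha}$. The constant coefficient forms $F^A_{BC}$ and $G^A_{BC}$ are \emph{null forms}: they vanish when all their arguments equal the same null covector. Throughout we assume the symmetry
\begin{equation}\label{sym}
F^A_{BC}=F^C_{BA}.
\end{equation}
This is the usual hypothesis of the local theory. It is automatic for a single equation and for semilinear systems.

\subsubsection{Rough description of the results}

Anderson and Pasqualotto \cite{AP} proved global existence for \eqref{eq} when the data are a sum of $N$ localized pieces, writing out the argument for a single equation. The admissible amplitude of the pieces depends on $N$ and on the ratio $d_\Pi$ of the largest to the smallest distance between the centers. They conjectured that the dependence on $d_\Pi$ can be removed.

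One would further like to know the true dependence on $N$, and whether any localization is needed at all. The strongest natural guess is that smallness in an unweighted space $H^s$ is enough. We show that this guess is false, and we find what replaces it.

\begin{theorem}[Rough version of Theorems \ref{T1}--\ref{T3}]
For the class of systems \eqref{eq}, smooth data that are small in $L^p$-based Sobolev norms give global solutions when $p=3/2$, and need not do so when $p>3/2$. For data localized around $N$ unit-separated points, the largest admissible amplitude has order $N^{-2/3}\log N$, uniformly in the configuration.
\end{theorem}

\subsubsection{Earlier work}

For data localized around one point, global existence under the null condition is due to Klainerman \cite{Kl} and Christodoulou \cite{Ch}. Translation-invariant norms go back to Klainerman--Ponce \cite{KP}, whose method needs higher dimensions or nonlinearities of higher order.

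For quadratic null forms in three dimensions, later results weaken the localization but keep a distinguished center. Pusateri--Shatah \cite{PS} use weights up to $|x|^2$. Gao--Yin \cite{GY} reach the weight $\jb x^{1+}$ for irrotational Chaplygin gases, and indicate an extension to systems whose quadratic terms are built from the null form $m(d\psi,d\chi)$, with $m$ the Minkowski metric. Zhang--Zhou \cite{ZZ} treat scalar equations at low regularity, assuming control of slightly more than two angular derivatives about the origin. For cubic systems, Gao--Li--Yin \cite{GLY} prove almost global existence in $H^s$ and global existence with the weight $\jb x^{0+}$. To our knowledge, \cite{AP} is the only previous global result for general quadratic null forms that is uniform in the distance between several centers.

\subsection{Structure of the paper}

Section \ref{S2} explains the ideas, Section \ref{S3} fixes notation, and Section \ref{S4} states the theorems. Section \ref{S5} contains pointwise estimates for free waves. Section \ref{S6} contains the trilinear, bilinear and energy estimates. The three theorems are proved in Sections \ref{S7}, \ref{S8} and \ref{S9}.

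\section{Motivation of the proof and overview of the main ideas}\label{S2}

\subsection{The energy estimate}

We commute only with translations. By Kirchhoff's formula, a free wave is a superposition of spherical fronts with some density $g$, one front issuing from each point. If a front meets a second wave at angle $\vartheta$, the null form gains a factor $\vartheta$, while the energy flux of the second wave through that front controls $\vartheta^2$. The exponent $3/2$ comes from the inequality
\begin{equation}\label{young}
t\,g\,\vartheta\le t^2g^{3/2}\vartheta^2+t^{-1}\vartheta^{-1}.
\end{equation}
The first term is an average of fluxes against $g^{3/2}$. The second is integrable over the sphere of directions, and causes only slow growth of the energy. This is a many-center version of Alinhac's ghost weight \cite{Al}. Fluxes through cones with different vertices also play a central role in \cite{AP}; see \cite{KRT} for physical space methods for null forms.

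\subsection{Closing the argument}

To apply this to the nonlinear solution, we need the nonlinearity to lie in $L^1_tW^{k,3/2}_x$. We prove that a null form of two free waves with $L^{3/2}$ data has size about $T^{-1/2}$ in $L^{3/2}([T,2T]\times\R^3)$. Any power better than $T^{-1/3}$ would be integrable, and the surplus pays for the loss of derivatives.

\subsection{The counterexample}

A free wave of amplitude $\delta/T$ on a ball of radius $T$ can focus with amplitude $\delta$ along a null segment of length $T$. It oscillates along the segment, so normally it has no cumulative effect on a high frequency wave traveling there. In a system, however, a tiny quasilinear term can make the polarization of the second wave rotate in step with the oscillation. That wave then grows like $e^{c\delta T}$, and $\delta T$ is the $L^{3/2}$ norm of the background data. Anderson--Zbarsky \cite{AZ} used geometric optics in a related way, to show linear instability of certain plane waves.

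\section{Setup}\label{S3}

We write $d$ for the spacetime gradient, $\nabla$ for the spatial gradient and $\p^I$ for spacetime derivatives. Implicit constants depend only on the system, unless stated otherwise. We write \eqref{eq} as $(\p_t^2-\Delta)\phi=\cN$.

\subsection{Classical null forms}

For $\sigma\in\Sp$ and a covector $b=(b_0,b')$, set
\[
n(\sigma)=(1,-\sigma),\qquad\bar b_\sigma=b'+\sigma b_0,\qquad\bar\p_\sigma v=\nabla v+\sigma\p_tv .
\]
Then $b=b_0n(\sigma)+(0,\bar b_\sigma)$. Hence bilinear and trilinear null forms $Q$ and $\cC$ satisfy
\begin{equation}\label{null}
|Q(n(\sigma),b)|\ls|\bar b_\sigma|,\qquad|\cC(n(\sigma),b,c)|\ls|\bar b_\sigma||c|+|b||\bar c_\sigma| .
\end{equation}
If $\omega\in\Sp$ minimizes $\sigma\mapsto|\bar b_\sigma|$, then
\begin{equation}\label{angle}
|\sigma-\omega|\,|b|\ls|\bar b_\sigma|\qquad\text{for all }\sigma\in\Sp.
\end{equation}
Indeed, $|\sigma-\omega||b_0|=|\bar b_\sigma-\bar b_\omega|\le2|\bar b_\sigma|$ and $|b|\ls|b_0|+|\bar b_\sigma|$.

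We recall a standard algebraic fact.

\begin{lemma}\label{alg}
If $F$ is a trilinear null form, then $F(d\psi,d^2\chi)=\sum_\gamma Q^\gamma(d\psi,d\p_\gamma\chi)$ for some bilinear null forms $Q^\gamma$.
\end{lemma}

\begin{proof}
We have $F(\xi,\xi,\xi)=l(\xi)m(\xi,\xi)$ with $l$ linear. Write $F(\zeta,\xi,\xi)-l(\xi)m(\zeta,\xi)=\zeta_\alpha q^\alpha(\xi)$. The $q^\alpha$ are quadratic and $\xi_\alpha q^\alpha=0$. Differentiating this identity and using Euler's identity gives $3q^\beta=\xi_\alpha(\p_{\xi_\alpha}q^\beta-\p_{\xi_\beta}q^\alpha)$. So $\zeta_\beta q^\beta$ is a linear combination of the symbols $(\zeta_\beta\xi_\alpha-\zeta_\alpha\xi_\beta)\xi_\gamma$.
\end{proof}

Consequently,
\begin{equation}\label{leib}
\p^I\cN\ \text{ is a sum of null forms }\ Q(d\p^J\phi^B,d\p^K\phi^C),\qquad|J|+|K|\le|I|+1 .
\end{equation}

\subsection{Standard estimates}

A \emph{free wave} is a finite energy solution of $\Box w=0$. Let $f=dw(0)$. If $\hat f$ is supported in $|\xi|\ls\lambda$ with $\lambda\ge1$, the dispersive estimate reads
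\begin{equation}\label{disp}
\|dw(t)\|_{L^q}\ls(\lambda^2/t)^{1-2/q}\|f\|_{L^{q'}},\qquad2\le q<\infty .
\end{equation}
For general $f$ we have
\begin{gather}
\|dw(t)\|_{L^3}\ls\jb t^{-1/3}\|f\|_{W^{1,3/2}},\label{L3}\\
\int_0^T\|dw(t)\|_{L^\infty}^2\,dt\ls\log(2+T)\,\|f\|_{H^2}^2,\label{str}\\
\sup_y\int_0^\infty\!\!\int_{\Sp}t^2|\bar\p_\sigma w|^2(t,y+t\sigma)\,d\sigma\,dt\le\|f\|_{L^2}^2.\label{flux}
\end{gather}
Estimate \eqref{L3} follows by summing \eqref{disp} over dyadic frequencies, and from Sobolev embedding when $t\le1$. Estimate \eqref{str} follows by the $TT^*$ argument from $\|\jb D^{-4}e^{it|D|}\|_{L^1\to L^\infty}\ls\jb t^{-1}$. Estimate \eqref{flux} is the energy inequality on a cone.

We also use the classical local theory (see \cite{HKM}). If $\|d\phi(0)\|_{H^{16}}\le\eps$ is small, there is a unique solution on $[0,2]$, with $\|d\p^I\phi(t)\|_{L^2}\ls\eps$ for $|I|\le16$. It continues, and retains any additional regularity, as long as $\|d\phi\|_{H^{16}}$ stays bounded and $\|d\phi\|_{L^\infty}$ stays small. By mollifying the data, we may prove a priori estimates for smooth solutions only.

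\section{Precise statement of the main theorems}\label{S4}

In the first two theorems we fix a system \eqref{eq} satisfying the null condition and \eqref{sym}.

\begin{theorem}[Non-localized data]\label{T1}
There is $\eps_0>0$ such that, if
\[
\|(\phi_1,\nabla\phi_0)\|_{H^{16}}+\|(\phi_1,\nabla\phi_0)\|_{W^{10,3/2}}\le\eps\le\eps_0,
\]
then \eqref{eq} has a unique global solution with $d\phi\in C([0,\infty);H^{16})$. It satisfies
\[
\|d\phi(t)\|_{H^{16}}\ls\eps\jb t^{C\eps},\qquad\|d\phi(t)\|_{H^9}\ls\eps,\qquad\|d\phi(t)\|_{L^\infty}\ls\eps\jb t^{-1/3}.
\]
Moreover, there is a free wave $\phi_+$ with $\|d(\phi-\phi_+)(t)\|_{H^9}\to0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}[Multi-localized data]\label{T2}
There is $c>0$, depending only on the system, with the following property. Let $x_1,\dots,x_N\in\R^3$, and let $(\phi_0,\phi_1)(x)=\sum_i(\phi_{0,i},\phi_{1,i})(x-x_i)$, where
\begin{equation}\label{bumps}
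|\nabla^k\phi_{0,i}|\le a\jb x^{-k-2},\qquad|\nabla^k\phi_{1,i}|\le a\jb x^{-k-3},\qquad0\le k\le17 .
\end{equation}
Then the solution is global, and scatters as in Theorem \ref{T1}, in either of these cases:
\begin{itemize}
\item[(i)] $a\le c/N$, with no condition on the points;
\item[(ii)] $a\le cN^{-2/3}\log(N+1)$, and $|x_i-x_j|\ge1$ for $i\ne j$.
\end{itemize}
\end{theorem}

These are the data of \cite{AP}, with $17$ derivatives in place of $19$. Part (i) already proves the conjecture made there.

\begin{theorem}[Sharpness]\label{T3}
There is a system \eqref{eq} with $M=8$, satisfying the null condition and \eqref{sym}, with the following property. For each integer $s\ge1$ there is $C_s$ such that, for every $T\ge C_s$, there are smooth data supported in $\{|x|\le6T\}$, with
\[
\|(\phi_0,\phi_1)\|_{C^s}\le C_sT^{-2}\log T,
\]
for which \eqref{eq} has no $C^2$ solution on $[0,2T]\times\R^3$.
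\end{theorem}

\begin{remark}
The data in Theorem \ref{T3} have $W^{s,p}$ norm $O(T^{3/p-2}\log T)$. This tends to zero for every $p>3/2$. So the exponent $3/2$ in Theorem \ref{T1} cannot be increased, however many derivatives are assumed.

A partition of unity splits the same data into $N\approx T^3$ pieces centered at points of $\mathbb Z^3$, which satisfy \eqref{bumps} with $a\ls N^{-2/3}\log N$. So Theorem \ref{T2}(ii) is optimal up to the value of $c$.

Finally, $\|f\|_{L^{3/2}}\ls\|\jb x^\mu f\|_{L^2}$ for $\mu>1/2$. Thus any weight $\jb x^\mu$ with $\mu>1/2$ suffices in $L^2$-based spaces. By Theorem \ref{T3}, no weight with $\mu<1/2$ does.
\end{remark}

\begin{remark}
Sharpness refers to the whole class of systems. We do not determine the threshold for the subclasses of scalar or semilinear equations, where it may be larger. Nor do we recover the finer, configuration-dependent decay estimates of \cite{AP}, or the large energy solutions constructed there.
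\end{remark}

\section{Geometry of interacting wave fronts}\label{S5}

\subsection{Free waves as superpositions of fronts}

Let $\Av_tf(x)=\frac1{4\pi}\int_{\Sp}f(x-t\sigma)\,d\sigma$. Integrating along rays from the sphere to infinity gives
\begin{equation}\label{trace}
\|\Av_t|\mu|\|_{L^\infty}\ls t^{-2}\|\nabla\mu\|_{L^1},\qquad\|\Av_t|f|\|_{L^\infty}\ls t^{-1/2}\|\nabla f\|_{L^2}.
\end{equation}
Taking $\mu=|f|^p$ and using H\"older's inequality, we get
\begin{equation}\label{mean}
\|\Av_t|f|\|_{L^\infty}\ls t^{-2/p}\|f\|_{L^p}^{1-1/p}\|\nabla f\|_{L^p}^{1/p}.
\end{equation}
For $f=(f_0,f_1,f_2,f_3)$, put $\mathcal D_\sigma f=\frac1{4\pi}(\sigma_i\sigma_j\p_if_j-\sigma_i\p_if_0)$, with Latin indices summed from $1$ to $3$.

\begin{lemma}\label{kir}
If $w$ is a free wave and $f=dw(0)$, then
\begin{equation}\label{rep}
dw(t,x)=t\int_{\Sp}n(\sigma)\,(\mathcal D_\sigma f)(x-t\sigma)\,d\sigma+O\big(\Av_t|f|(x)\big).
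\end{equation}
In particular, $\|dw(t)\|_{L^\infty}\ls(t^{-1/2}+t^{-1/3})\|f\|_{W^{2,3/2}}$.
\end{lemma}

\begin{proof}
Kirchhoff's formula gives $w=\Av_t[w(0)]+\frac t{4\pi}\int(f_0-\sigma_jf_j)(x-t\sigma)\,d\sigma$. The gradient of the first term is $O(\Av_t|f|)$. For a fixed smooth function $\alpha$ on $\Sp$,
\[
d\Big[t\int\alpha(\sigma)g(x-t\sigma)\,d\sigma\Big]=-t\int\alpha(\sigma)n(\sigma)(\sigma\cdot\nabla g)(x-t\sigma)\,d\sigma+O(\Av_t|g|).
\]
To see this, note that the tangential part of $t\nabla g(x-t\sigma)$ is $-\nabla_\sigma[g(x-t\sigma)]$, and integrate it by parts on $\Sp$. This proves \eqref{rep}. For the last claim, apply \eqref{mean} with $p=3/2$ to $\nabla f$, and use \eqref{trace} together with $W^{2,3/2}\subset H^1$.
\end{proof}

\subsection{A maximal function over angular caps}

Fix $R\ge2$ and $t\in[R,2R]$. For dyadic $\theta\in[R^{-1/2},1]$, let $\Omega_\theta$ be a maximal $\theta$-separated subset of $\Sp$. Let $\rho\in C_c^\infty(\{|z|<3\})$ satisfy $0\le\rho\le1$ and $\rho=1$ for $|z|\le2$. Put $\rho_{\theta\kappa}(\sigma)=\rho((\sigma-\kappa)/\theta)$ and
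\[
\cM f(t,x)=\sup_\theta\sup_{\kappa\in\Omega_\theta}\Big|t\int_{\Sp}\rho_{\theta\kappa}(\sigma)\Big(1,\frac{\sigma-\kappa}\theta\Big)(\mathcal D_\sigma f)(x-t\sigma)\,d\sigma\Big| .
\]

\begin{lemma}\label{max}
If $\hat f$ is supported in $|\xi|\ls\lambda$ with $\lambda\ge1$, then for $2\le q\le\infty$,
\[
\|\cM f(t)\|_{L^q}\ls\log R\;(\lambda^2/R)^{1-2/q}\|f\|_{L^{q'}} .
\]
\end{lemma}

\begin{proof}
Insert a smooth frequency cutoff and linearize the supremum. By interpolation, it suffices to treat $q=\infty$ and $q=2$. For $q=\infty$, \eqref{trace} gives $\cM f\ls t\Av_t|\nabla f|\ls t^{-1}\|\nabla^2f\|_{L^1}\ls\lambda^2t^{-1}\|f\|_{L^1}$.

For $q=2$, fix one of the $O(\log R)$ values of $\theta$, and bound the supremum in $\kappa$ by the $\ell^2$ norm. By Plancherel's theorem, it suffices to show that
\begin{equation}\label{sq}
\sum_{\kappa\in\Omega_\theta}\Big|\int_{\Sp}\chi_\kappa(\sigma)e^{-i\sigma\cdot\zeta}\,d\sigma\Big|^2\ls|\zeta|^{-2}
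\end{equation}
whenever $\chi_\kappa$ is supported in $|\sigma-\kappa|\le3\theta$ and $|\nabla^j\chi_\kappa|\ls\theta^{-j}$ for $j\le2$.

Let $r_\kappa$ be the distance from $\kappa$ to $\{\pm\zeta/|\zeta|\}$. If $r_\kappa\ge6\theta$, two integrations by parts bound the integral by $C\theta^2(1+|\zeta|\theta r_\kappa)^{-2}$. These caps therefore contribute at most
\[
C\theta^2\int_0^\infty(1+|\zeta|\theta r)^{-4}\,r\,dr\ls|\zeta|^{-2}.
\]
There remain $O(1)$ caps. For each of them, integrate first in the angle around $\zeta$. This leaves $\int_{-1}^1\alpha(z)e^{-i|\zeta|z}dz$, where $\alpha$ has supremum and total variation $O(1)$. That integral is $O(|\zeta|^{-1})$, and \eqref{sq} follows.
\end{proof}

The next lemma splits a null form into small and large angles and optimizes the splitting at each point, in the manner of Hedberg \cite{He}.

\begin{lemma}\label{hed}
Let $w$ be a free wave with $dw(0)=f$, let $v$ be a $C^1$ function, and set
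\[
\cG(t,x)=t\int_{\Sp}|\nabla f|(x-t\sigma)\,|\bar\p_\sigma v(t,x)|^2\,d\sigma .
\]
Then, for every bilinear null form $Q$ and $t\in[R,2R]$,
\[
|Q(dw,dv)|\ls(\cG\,\cM f)^{1/2}+|dv|\big(R^{-1/2}\cM f+\Av_t|f|\big).
\]
\end{lemma}

\begin{proof}
Let $b=dv(t,x)\ne0$, and take $\omega$ as in \eqref{angle}. By \eqref{rep}, it suffices to bound
\[
X=t\int Q(n(\sigma),b)\,(\mathcal D_\sigma f)(x-t\sigma)\,d\sigma .
\]
We claim that, for each dyadic $\theta\in[R^{-1/2},1]$,
\begin{equation}\label{split}
|X|\ls\theta|b|\,\cM f+\cG/(\theta|b|).
\end{equation}
By \eqref{null}, the directions with $|\bar b_\sigma|\gtrsim\theta|b|$ contribute at most $C\cG/(\theta|b|)$. If $|\bar b_\omega|\ge\theta|b|$, this covers every $\sigma$.

Otherwise, pick $\kappa\in\Omega_\theta$ with $|\kappa-\omega|\le\theta$. By \eqref{angle}, $|\bar b_\sigma|\gtrsim\theta|b|$ on the support of $1-\rho_{\theta\kappa}$. In the remaining part, write
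\[
Q(n(\sigma),b)=Q(n(\kappa),b)-Q((0,\sigma-\kappa),b).
\]
Since $|\bar b_\kappa|\le2\theta|b|$, this part is $O(\theta|b|\cM f)$. This proves \eqref{split}.

Since $\rho_{1\kappa}=1$ on $\Sp$, we also have $|X|\ls|b|\cM f$. Now let $\theta_*=|b|^{-1}(\cG/\cM f)^{1/2}$. If $\theta_*\ge1$, use this last bound. Otherwise use \eqref{split} with $\theta\approx\max(\theta_*,R^{-1/2})$.
\end{proof}

\section{Main estimates}\label{S6}

We say that a finite positive measure $\nu$ on $[0,T]$ \emph{controls $\psi$ at order $j$} if
\[
d\psi(t)=\int_{[0,t]}dw^s(t)\,d\nu(s),\qquad0\le t\le T,
\]
where the $w^s$ are free waves with $\|dw^s(s)\|_{W^{j,3/2}}\ls1$. We write $|\nu|$ for the total mass.

\subsection{The trilinear estimate}

Let $V=(V^i)$ be a vector valued function. For $\mu\ge0$ and $\tau=t-s\ge0$, define
\[
D_{\mu,s}(t,x)=\tau^2\int_{\Sp}\mu(x-\tau\sigma)\,|\bar\p_\sigma V(t,x)|^2\,d\sigma .
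\]
The energy and the averaged flux of $V$ are
\[
E(t)=\|dV(t)\|_{L^2}^2,\qquad\Phi(T)=\sup_{0\le s\le T}\ \sup_{\|\mu\|_{W^{1,1}}\le1}\int_s^T\!\!\int D_{\mu,s}\,dx\,dt .
\]
By \eqref{trace}, $\Phi(T)\ls\int_0^TE\,dt$, so $\Phi$ is finite whenever $E$ is bounded. Let $k(\tau)=\min(\tau^{-1/2},\tau^{-1})$ for $\tau>0$, and $k(\tau)=0$ otherwise. Then $\int_0^Tk*\nu\,dt\ls|\nu|\log(2+T)$.

\begin{proposition}\label{tri}
If $\nu$ controls $\psi$ at order $2$ and $\cC$ is a trilinear null form, then
\[
\int_0^T\!\!\int|\cC(d\psi,dV^i,dV^j)|\,dx\,dt\ls|\nu|\,\Phi(T)+\int_0^T(k*\nu)\,E\,dt .
\]
\end{proposition}

\begin{proof}
It suffices to treat one wave $w=w^s$. Let $f=dw(s)$ and $\tau=t-s$. For $\tau\le1$ we use the bound $|dw|\ls\tau^{-1/2}$ from Lemma \ref{kir}.

At a point where $dV\neq0$, put $\vartheta(\sigma)=|\bar\p_\sigma V|/|dV|$. Applying \eqref{angle} to the largest of the $dV^i$, we find $\omega\in\Sp$ with
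\begin{equation}\label{theta}
|\sigma-\omega|\ls\vartheta(\sigma)\ls1 .
\end{equation}
By \eqref{null} and \eqref{rep},
\begin{equation}\label{point}
|\cC(dw,dV^i,dV^j)|\ls|dV|^2\Big(\tau\int_{\Sp}|\nabla f|(x-\tau\sigma)\,\vartheta(\sigma)\,d\sigma+\Av_\tau|f|\Big).
\end{equation}
By \eqref{mean}, $\Av_\tau|f|\ls\tau^{-4/3}$. In the integral we use \eqref{young}, which is a case of the weighted arithmetic-geometric mean inequality. By \eqref{theta}, $\int\vartheta^{-1}d\sigma\ls1$. So for $\tau\ge1$ the right side of \eqref{point} is
\[
\ls D_{\mu,s}+\tau^{-1}|dV|^2,\qquad\mu=|\nabla f|^{3/2}.
\]
Since $\|\mu\|_{W^{1,1}}\ls\|f\|_{W^{2,3/2}}^{3/2}\ls1$, the claim follows by integration.
\end{proof}

\subsection{The bilinear estimate}

Let $\cI_1=[0,2)$, and $\cI_R=[R,2R)$ for dyadic $R\ge2$.

\begin{proposition}\label{bil}
Let $w_1,w_2$ be free waves, let $s_1,s_2\in\R$, and let $\cI=(s_1+\cI_{R_1})\cap(s_2+\cI_{R_2})$. For every bilinear null form $Q$,
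\[
\|Q(dw_1,dw_2)\|_{L^{3/2}(\cI\times\R^3)}\ls\prod_{i=1,2}R_i^{-1/4}\log^{1/2}(2R_i)\,\|dw_i(s_i)\|_{W^{1,3/2}} .
\]
\end{proposition}

\begin{proof}
Let $P_\lambda$, $\lambda\ge1$, be the inhomogeneous Littlewood--Paley projections, and let $\Pi(c_0,c')=(c_0,\nabla\Delta^{-1}\operatorname{div}c')$. For $1<p<\infty$, $\Pi$ is bounded on $L^p$. Also $\|\nabla P_\lambda\Pi c\|_{L^1}\ls\lambda\|c\|_{L^1}$; for $\lambda=1$ this follows by summing over homogeneous dyadic frequencies.

{\bf Step 1.} Let $w$ be the free wave with $dw(0)=f=P_\lambda\Pi c$, and let $v$ be a free wave. We claim that
\begin{equation}\label{asym}
\|Q(dw,dv)\|_{L^{3/2}(\cI_R\times\R^3)}\ls\lambda^{3/2}R^{-1/2}\log(2R)\,\|c\|_{L^1}^{1/2}\|c\|_{L^{3/2}}^{1/2}\|dv(0)\|_{L^2}.
\end{equation}
We normalize $\|dv(0)\|_{L^2}=1$, and note that $\|f\|_{L^{6/5}}\ls\|c\|_{L^1}^{1/2}\|c\|_{L^{3/2}}^{1/2}$.

Suppose $R=1$. Bernstein's inequality and \eqref{disp} give
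\[
\|dw(t)\|_{L^6}\ls\min(\lambda^2,\lambda^{4/3}t^{-2/3})\|f\|_{L^{6/5}}\le\lambda^{3/2}t^{-1/2}\|f\|_{L^{6/5}},
\]
and \eqref{asym} follows by H\"older's inequality.

Suppose $R\ge2$, and apply Lemma \ref{hed}. By \eqref{flux} and Lemma \ref{max}, on $\cI_R\times\R^3$ we have
\[
\|\cG\|_{L^1}\ls R^{-1}\|\nabla f\|_{L^1}\ls\lambda R^{-1}\|c\|_{L^1},\qquad\|\cM f\|_{L^3}\ls\lambda^{2/3}\log R\,\|c\|_{L^{3/2}}.
\]
Since $\|(\cG\cM f)^{1/2}\|_{L^{3/2}}\le\|\cG\|_{L^1}^{1/2}\|\cM f\|_{L^3}^{1/2}$, the first term in Lemma \ref{hed} satisfies \eqref{asym}.

For the other terms we place $dv$ in $L^2_x$. Lemma \ref{max} gives
\[
\|R^{-1/2}\cM f(t)\|_{L^6}\ls\lambda^{4/3}R^{-7/6}\log R\,\|f\|_{L^{6/5}}.
\]
Interpolating \eqref{mean} for $p=6/5$ with $\|\Av_t|f|\|_{L^{6/5}}\le\|f\|_{L^{6/5}}$ gives
\[
\|\Av_t|f|\|_{L^6}\ls\lambda^{2/3}R^{-4/3}\|f\|_{L^{6/5}}.
\]
Taking the $L^{3/2}$ norm in time costs $R^{2/3}$. This proves \eqref{asym}.

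{\bf Step 2.} We symmetrize by the usual bilinear interpolation argument, as in \cite{KT}. Suppose first that $dw_i(s_i)=P_{\lambda_i}\Pi c^i$. Decompose $c^i=\sum_{j\in\mathbb Z}c^i_j$ according to the decreasing rearrangement of $|c^i|$, so that $c^i_j$ is supported on a set of measure at most $2^j$ and
\[
\|c^i_j\|_{L^\infty}\le2^{-2j/3}\alpha^i_j,\qquad\|\alpha^i\|_{\ell^2}\le\|\alpha^i\|_{\ell^{3/2}}\ls\|c^i\|_{L^{3/2}}.
\]
Put $K_i=\lambda_i^{3/2}R_i^{-1/2}\log(2R_i)$. We may apply \eqref{asym} with either wave in the role of $w$. The contribution of the pair $(c^1_j,c^2_l)$ is therefore
\[
\ls\alpha^1_j\alpha^2_l\min\big(K_12^{(j-l)/6},\,K_22^{(l-j)/6}\big).
\]
By Schur's test, the sum over $j$ and $l$ is $\ls(K_1K_2)^{1/2}\|c^1\|_{L^{3/2}}\|c^2\|_{L^{3/2}}$.

In general, write $P_{\lambda_i}dw_i(s_i)=P_{\lambda_i}\Pi c^i$, where $c^i$ is a slightly wider projection of $dw_i(s_i)$. Then $\|c^i\|_{L^{3/2}}\ls\lambda_i^{-1}\|dw_i(s_i)\|_{W^{1,3/2}}$. Each frequency thus carries a factor $\lambda_i^{-1/4}$, and we can sum.
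\end{proof}

\subsection{The bootstrap assumption and the energy estimate}\label{frame}

Let $\eps\le\eta\le\Lambda$, where $\eta$ is small but $\Lambda$ need not be. Let $\phi$ solve \eqref{eq} on $[0,T_*]$, with $T_*\ge2$ and
\[
\|d\phi(0)\|_{H^{16}}\le\eps,\qquad\|d\phi(0)\|_{W^{10,3/2}}\le\Lambda .
\]
Our only bootstrap assumption is
\begin{equation}\label{boot}
\big\|\jb t^{7/20}S\big\|_{L^{3/2}([0,T_*])}\le\eta,\qquad\text{where }S(t)=\sum_{|I|\le10}\|\p^I\cN(t)\|_{L^{3/2}} .
\end{equation}
Since $\cN$ is quadratic, $S$ is finite and continuous as long as the $H^{16}$ solution exists, and $S\ls\eps^2$ on $[0,2]$. In particular, \eqref{boot} holds for $T_*=2$.

As $7/20>1/3$, \eqref{boot} implies $\int_0^{T_*}S\ls\eta$. Let $\phi^{\rm lin}$ be the free wave with the same data as $\phi$. By Duhamel's formula, whenever $|I|+j\le10$,
\begin{equation}\label{nu}
\begin{aligned}
\nu&=\Lambda\delta_0+S\,ds&&\text{controls }\p^I\phi\text{ at order }j,\\
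\nu'&=\eps^2\delta_0+S\,ds&&\text{controls }\p^I(\phi-\phi^{\rm lin})\text{ at order }j.
\end{aligned}
\end{equation}
Here we used that the data of $\p^I(\phi-\phi^{\rm lin})$ are sums of derivatives of $\cN$ at $t=0$. Note that $|\nu|\ls\Lambda$ and $|\nu'|\ls\eta$. The embedding $W^{10,3/2}\subset H^9$ and \eqref{str} give
\begin{equation}\label{low}
\|d\phi(t)\|_{H^9}\ls\eps+\int_0^tS\ls\eta,\qquad\int_0^T\|d\phi\|_{L^\infty}^2\,dt\ls\eta^2\log(2+T).
\end{equation}

From now on $V=(\p^I\phi)_{|I|\le16}$, and $E$, $\Phi$, $D_{\mu,s}$ refer to this $V$. Define
\[
\cT=\sum|\cC(d\p^J\phi^B,dV^i,dV^j)|,
\]
where the sum runs over $|J|\le8$, all $B,i,j$, and a basis $\{\cC\}$ of the trilinear null forms. Proposition \ref{tri} applies to each term.

Let $h^{\alpha\beta}_{AC}=\sum_B(F^A_{BC})^{\gamma\alpha\beta}\p_\gamma\phi^B$ and $g^{\alpha\beta}=m^{\alpha\beta}+h^{\alpha\beta}$. By \eqref{sym}, these are symmetric matrices. We let them act on each $\p^I\phi$, and define the energy current
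\[
P^\alpha=-g^{\alpha\beta}\p_\beta V\cdot\p_tV+\tfrac12\delta^\alpha_0\,g^{\beta\gamma}\p_\beta V\cdot\p_\gamma V .
\]
By \eqref{low}, $P^0\approx|dV|^2$. For $\mu\ge0$, define the weight
\[
q_{\mu,s}(t,x)=\int_{|x-y|<t-s}\mu(y)\,dy .
\]

\begin{lemma}\label{en}
We have $|\p_\alpha P^\alpha|\ls\cT$. For $q=q_{\mu,s}$,
\begin{equation}\label{ghost}
P^\alpha\p_\alpha q\ge\tfrac14D_{\mu,s}-C\,\p_tq\,\big(\cT+|d\phi|^2|dV|^2\big).
\end{equation}
Moreover, for $T\le T_*$,
\begin{equation}\label{EPhi}
E(T)+\Phi(T)\ls\eps^2+\int_0^T\!\!\int\cT\,dx\,dt+\int_0^T\|d\phi\|_{L^\infty}^2E\,dt .
\end{equation}
\end{lemma}

\begin{proof}
By the symmetry of $g$,
\[
\p_\alpha P^\alpha=-g^{\alpha\beta}\p_\alpha\p_\beta V\cdot\p_tV-\p_\alpha h^{\alpha\beta}\p_\beta V\cdot\p_tV+\tfrac12\p_th^{\alpha\beta}\p_\alpha V\cdot\p_\beta V .
\]
Commute \eqref{eq} and apply Lemma \ref{alg}. Each component of $g^{\alpha\beta}\p_\alpha\p_\beta V$ is a sum of null forms $Q(d\p^J\phi^B,d\p^K\phi^C)$ with $|J|,|K|\le16$ and $|J|+|K|\le17$. One of $|J|,|K|$ is at most $8$, so the first term is $O(\cT)$. The second term is $O(\cT)$ by Lemma \ref{alg}, with the Hessian falling on $\phi$. The third is $O(\cT)$ by definition.

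Next, $dq=\tau^2\int\mu(x-\tau\sigma)\,n(\sigma)\,d\sigma$ with $\tau=t-s$. Using $n(\sigma)\p_tV=dV-(0,\bar\p_\sigma V)$, we compute
\[
P^\alpha n_\alpha(\sigma)=\tfrac12|\bar\p_\sigma V|^2-\tfrac12h^{\alpha\beta}\p_\alpha V\cdot\p_\beta V+O\big(|d\phi||\bar\p_\sigma V||dV|\big).
\]
The middle term is $O(\cT)$. Applying Cauchy's inequality to the last term gives \eqref{ghost}.

Integrating $\p_\alpha P^\alpha$ bounds $E(T)$. If $\|\mu\|_{W^{1,1}}\le1$, then $0\le q\le1$, and $\p_tq\ls1$ by \eqref{trace}. Integrating $\p_\alpha(qP^\alpha)$ over $[s,T]\times\R^3$ and using \eqref{ghost} then bounds $\Phi(T)$.
\end{proof}

\subsection{Decay of the nonlinearity}

\begin{proposition}\label{src}
Assume \eqref{boot}. Suppose that $E(t)+\Phi(t)\le\cE^2\jb t^{1/40}$ on $[0,T_*]$, where $\cE\ge\eps$. Then
\[
\big\|\jb t^{7/20}S\big\|_{L^{3/2}([0,T_*])}\ls\Lambda^{12/7}\cE^{2/7}.
\]
\end{proposition}

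\begin{proof}
On $[0,2]$ we have $S\ls\eps^2$, which suffices. Fix $2\le T\le T_*$, and let $\mathcal R=[T/2,T]\times\R^3$. Sobolev norms on $\mathcal R$ include time derivatives.

{\bf Step 1: low derivatives.} We claim that
\begin{equation}\label{lowN}
\|\cN\|_{W^{8,3/2}(\mathcal R)}\ls\Lambda^2T^{-1/2}\log T .
\end{equation}
By \eqref{leib} and \eqref{nu}, it suffices to estimate $Q(d\psi_1,d\psi_2)$ when $\nu$ controls both $\psi_i$ at order $1$. Expand this as a double integral in $d\nu(s_1)\,d\nu(s_2)$. Split it according to $t-s_i\in\cI_{R_i}$, with dyadic $R_i\le T$. By symmetry, assume $R_2\le R_1$.

Partition $[T/2,T]$ into intervals $\cJ$ of length comparable to $R_2$, and put $\cJ_i=(\cJ-\cI_{R_i})\cap[0,T]$. If $R_i\le T/8$, then $\cJ_i\subset[T/4,T]$. In that case
\[
\nu(\cJ_i)\ls R_i^{1/3}\|S\|_{L^{3/2}(\cJ_i)},\qquad\|S\|_{L^{3/2}([T/4,T])}\ls\Lambda T^{-1/3}.
\]
If $R_i>T/8$, we use $\nu(\cJ_i)\ls\Lambda$ instead. The intervals $\cJ_2$ have bounded overlap, and there are $O(1)$ of them when $R_2>T/8$. In all cases, therefore,
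\[
\sup_\cJ\nu(\cJ_1)\ls\Lambda(R_1/T)^{1/3},\qquad\Big(\sum_\cJ\nu(\cJ_2)^{3/2}\Big)^{2/3}\ls\Lambda(R_2/T)^{1/3}.
\]
Apply Minkowski's inequality and Proposition \ref{bil} on each $\cJ$, and sum over $\cJ$ in $\ell^{3/2}$. The pair $(R_1,R_2)$ contributes at most $C\Lambda^2T^{-2/3}(R_1R_2)^{1/12}\log T$. Summing over $R_1,R_2\le T$ gives \eqref{lowN}.

{\bf Step 2: high derivatives.} By \eqref{leib}, the derivatives of $\cN$ of order at most $15$ are sums of terms $Q=Q(d\psi,dV^i)$, where $\psi=\p^J\phi^B$ and $|J|\le8$. Such a term satisfies $|Q|^2\ls|d\psi||dV^i||Q|\ls|d\psi|\,\cT$. By H\"older's inequality,
\[
\|Q\|_{L^{3/2}(\mathcal R)}\ls\|\cT\|_{L^1(\mathcal R)}^{1/2}\|d\psi\|_{L^3(\mathcal R)}^{1/2}.
\]
Proposition \ref{tri} gives $\|\cT\|_{L^1(\mathcal R)}\ls\Lambda\cE^2T^{1/40}\log T$. From \eqref{L3}, \eqref{nu} and Minkowski's inequality, $\|d\psi\|_{L^3(\mathcal R)}\ls\Lambda\log^{1/3}T$. Hence
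\begin{equation}\label{highN}
\|\cN\|_{W^{15,3/2}(\mathcal R)}\ls\Lambda\cE\,T^{1/80}\log T .
\end{equation}

{\bf Step 3: interpolation.} We have $10=\frac57\cdot8+\frac27\cdot15$. The Gagliardo--Nirenberg inequality holds uniformly on slabs of thickness at least one. So \eqref{lowN} and \eqref{highN} give
\[
\|S\|_{L^{3/2}([T/2,T])}\ls\Lambda^{12/7}\cE^{2/7}\,T^{-99/280}\log T .
\]
Since $99/280>7/20$, we can sum over $T=2^{-j}T_*\ge2$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S7}

Take $\Lambda=\eta=\eps$, and assume \eqref{boot}. By \eqref{EPhi} and Proposition \ref{tri},
\[
E(T)+\Phi(T)\ls\eps^2+\eps\,\Phi(T)+\int_0^T\big(k*\nu+\|d\phi\|_{L^\infty}^2\big)E\,dt .
\]
For small $\eps$ we absorb the term $\eps\Phi(T)$. Gr\"onwall's inequality and \eqref{low} then give $E(T)+\Phi(T)\ls\eps^2\jb T^{C\eps}$.

Proposition \ref{src} now applies with $\cE\approx\eps$. It improves the right side of \eqref{boot} to $C\eps^2\le\eta/2$. By continuity and the continuation criterion, the solution is global, and these bounds hold for all time.

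The $H^9$ bound is \eqref{low}, and scattering follows from $\int_0^\infty\|\cN\|_{H^9}\,dt\ls\int_0^\infty S\,dt<\infty$. By Lemma \ref{kir} and Sobolev embedding, free waves satisfy $\|dw(t)\|_{L^\infty}\ls\jb t^{-1/3}\|dw(0)\|_{W^{3,3/2}}$. Splitting Duhamel's integral at $t/2$ and using \eqref{boot}, we obtain
\[
\|d\phi(t)\|_{L^\infty}\ls\eps\jb t^{-1/3}+\eps\jb t^{-7/20}\log^{1/3}(2+t)\ls\eps\jb t^{-1/3}.\qed
\]

\section{Proof of Theorem \ref{T2}}\label{S8}

Since $\jb x^{-3}\in L^{3/2}\cap L^2$, part (i) follows from Theorem \ref{T1} and the triangle inequality. Part (i) also implies part (ii) for bounded $N$, after decreasing $c$. We may therefore take
\[
a=LN^{-2/3},\qquad L=c\log N\ge1,
\]
with $c$ small and $N$ large in terms of $c$. The $L^{3/2}$ norm of the data may now be large, but their energy is a negative power of $N$.

{\bf Step 1: the size of the data.} Let $\Gamma_j(x)=\sum_i\jb{x-x_i}^{-j}$. The points are separated, so $\Gamma_4\ls1$ and $\|\Gamma_4\|_{W^{1,1}}\approx N$. Also
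\[
\|\Gamma_3\|_{L^p}\ls N^{1/p}\log N,\qquad3/2\le p\le\infty .
\]
To see this, split $\jb x^{-3}$ at $|x|=N$. The inner parts sum to $O(\log N)$ in $L^\infty$ and to $O(N\log N)$ in $L^1$. The outer parts sum to $O(1)$ in $L^p$, by the triangle inequality. Thus Section \ref{frame} applies with
\[
\eps\approx N^{-1/6}\log^2N,\qquad\eta=N^{-1/30},\qquad\Lambda\approx\log^2N .
\]
Assume \eqref{boot}. Write $\cT\le\cT^{\rm lin}+\cT^{\rm nl}$, by splitting $\phi=\phi^{\rm lin}+(\phi-\phi^{\rm lin})$ in the first argument of each form. By \eqref{nu} and Proposition \ref{tri},
\begin{equation}\label{Tnl}
\int_0^T\!\!\int\cT^{\rm nl}\,dx\,dt\ls\eta\,\Phi(T)+\int_0^T(k*\nu')E\,dt .
\end{equation}

{\bf Step 2: a pointwise bound for $\cT^{\rm lin}$.} Let $\mu=\Gamma_4/\|\Gamma_4\|_{W^{1,1}}$ and $D=D_{\mu,0}$. We claim that, for every $K>0$,
\begin{equation}\label{Tlin}
\cT^{\rm lin}\ls KD+\big(\ell_K(t)+e(t)\big)|dV|^2,
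\end{equation}
where
\[
\ell_K(t)=at\min\Big(1,\frac{aN}{Kt}\Big)^3,\qquad e(t)=\min(a\log N,\,\Lambda t^{-4/3}).
\]
Apply \eqref{point} with $f=d\p^J\phi^{\rm lin}(0)$, $|J|\le8$. By \eqref{bumps}, $|f|\ls a\Gamma_3$ and $|\nabla f|\ls a\Gamma_4$. Together with \eqref{mean}, the first bound gives $\Av_t|f|\ls e(t)$.

Put $\vartheta_0=aN/(Kt)$. Where $\vartheta\ge\vartheta_0$, we have $at\,\Gamma_4\,\vartheta\ls Kt^2\mu\,\vartheta^2$, which gives the term $KD$. By \eqref{theta}, the set where $\vartheta<\vartheta_0$ has measure $O(\min(1,\vartheta_0)^2)$, and on it $\vartheta\ls\min(1,\vartheta_0)$. Since $\Gamma_4\ls1$, this set gives the term $\ell_K$. This proves \eqref{Tlin}.

With $t_1=N^{2/5}$, direct integration gives
\begin{equation}\label{ints}
\int_0^\infty\ell_K\ls\frac{L^3}{K^2},\qquad\int_{t_1}^\infty\ell_K\ls\frac{L^4N^{-1/15}}{K^3},\qquad\int_0^\infty e\ls(a\log N)^{1/4}\Lambda^{3/4}\ls1 .
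\end{equation}
Insert \eqref{Tnl} and \eqref{Tlin} into \eqref{EPhi}, with $K$ a small constant, and absorb the flux terms. We obtain
\begin{equation}\label{gron}
E(T)+\Phi(T)\ls\eps^2+\int_0^T\gamma E\,dt,
\end{equation}
where the function $\gamma\ge0$ satisfies
\[
\int_0^{\min(t_1,T_*)}\gamma\ls L^3,\qquad\int_{t_1}^T\gamma\ls1+\eta\log(2+T)\quad(t_1\le T\le T_*).
\]

{\bf Step 3: times up to $t_1$.} Gr\"onwall's inequality in \eqref{gron} would lose $e^{CL^3}$. An exponential weight reduces the loss to $e^{CL}$.

Let $t_2=\min(t_1,T_*)$ and $Y=\eps^2+\sup_{[0,t_2]}E$. By \eqref{gron}, $\Phi(t_2)\ls L^3Y$. Hence \eqref{Tnl} gives
\[
\int_0^{t_2}\!\!\int\cT^{\rm nl}\,dx\,dt\ls\eta\,Y\log^3N .
\]
Take $q=K_1L\,q_{\mu,0}$, where $K_1$ is a large constant. Then $0\le q\le K_1L$. For $t\le t_1$ we have $\p_tq\ls K_1Lt^2/N$, so $\p_tq\le1$ once $N$ is large. By Lemma \ref{en},
\[
\frac d{dt}\int e^{-q}P^0\,dx+\frac{K_1L}4\int e^{-q}D\,dx\le C\int e^{-q}\big(\cT+|d\phi|^2|dV|^2\big)dx,
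\]
with $C$ independent of $K_1$. Apply \eqref{Tlin} with $K=L$, and fix $K_1$ large enough to absorb the term in $D$. By \eqref{ints}, $\int\ell_L\ls L$. Gr\"onwall's inequality and \eqref{low} now give
\[
Y\ls e^{CL}\big(\eps^2+\eta\,Y\log^3N\big),
\]
where $C$ depends only on the system. Choose $c$ so that $e^{CL}\le N^{1/50}$. Since $\eta=N^{-1/30}$, the last term can be absorbed, and $Y\ls N^{1/50}\eps^2$.

{\bf Step 4: conclusion.} Return to \eqref{gron}, and apply Gr\"onwall's inequality from time $t_1$ onward. For large $N$ and all $T\le T_*$,
\[
E(T)+\Phi(T)\ls L^3N^{1/50}\eps^2\jb T^{C\eta},\qquad\text{so}\qquad E(T)+\Phi(T)\le N^{-3/10}\jb T^{1/40}.
\]
Proposition \ref{src}, with $\cE=N^{-3/20}$, bounds the left side of \eqref{boot} by $C\Lambda^{12/7}N^{-3/70}$. This is at most $\eta/2$ for large $N$. Global existence and scattering follow as in Section \ref{S7}.\qed

\section{Proof of Theorem \ref{T3}}\label{S9}

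Let $Q(\psi,\chi)=\p_1\psi\,\p_2\chi-\p_2\psi\,\p_1\chi$. The unknowns are two real symmetric traceless $2\times2$ matrices $W,\widetilde W$, a vector $v\in\R^2$, and two scalars $p,z$. The system is
\begin{equation}\label{ce}
\begin{gathered}
\Box W=0,\qquad\Box\widetilde W=0,\qquad\Box p=0,\\
\Box v=Q(W,v)+Q(\widetilde W,\p_1v),\\
(1+\p_tv^1)\,\Box z=m(dp,dp).
\end{gathered}
\end{equation}
All its quadratic terms are null forms, and \eqref{sym} holds because $\widetilde W$ is symmetric. The instability takes place in the equation for $v$. The last equation only converts it into a breakdown.

Set $\beta=24s+12$ and $\delta=\beta T^{-1}\log T$, with $T$ large. Implicit constants may now depend on $s$, but not on $T$.

{\bf Step 1: the background.} We use a focus wave mode, a type of solution introduced by Brittingham \cite{Br}. Write $x'=(x_2,x_3)$ and $\xi=(\xi_2,\xi_3)$. Choose $\zeta\in C_c^\infty(\{|\xi|<1\})$ with $\int i\xi_2\zeta\,d\xi=1$, and put
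\[
Z(t,x)=\int_{\R^2}\exp i\Big(\xi\cdot x'+\frac{t+x_1}2+|\xi|^2\,\frac{t-x_1}2\Big)\,\zeta(\xi)\,d\xi .
\]
Then $\Box Z=0$ and $\p_2Z(t,te_1)=e^{it}$. By stationary phase, every derivative of $Z$ at $t=0$ is $O(\jb x^{-1})$, and decays rapidly in the region $|x'|\ge2|x_1|$.

Let $\chi$ be smooth, supported in $\frac18\le|x|\le6$, and equal to $1$ on $\frac14\le|x|\le4$. Let $Z_T$ be the free wave with data $\chi(x/T)(Z,\p_tZ)(0,x)$. These data are $O(T^{-1})$ in every $C^k$. By Kirchhoff's formula, all derivatives of $Z_T$ are $O(1)$ for $0\le t\le2T$.

For $t\in[T,2T]$, the sphere $|y-te_1|=t$ lies in $\{|y|\le4T\}$. On this sphere, the data of $Z-Z_T$ vanish unless $|y|\le T/4$. There $0\le y_1=|y|^2/(2t)\le|y|/8$, so these data decay rapidly. Kirchhoff's formula therefore gives
\begin{equation}\label{ray}
\p_2Z_T(t,te_1)=e^{it}+O(T^{-1}),\qquad T\le t\le2T .
\end{equation}
With $\lambda\in[T^4,2T^4]$ to be chosen, set
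\[
H=\begin{pmatrix}\operatorname{Re}Z_T&\operatorname{Im}Z_T\\\operatorname{Im}Z_T&-\operatorname{Re}Z_T\end{pmatrix},\qquad W=\delta H,\qquad\widetilde W=\lambda^{-1}H .
\]
The data of $W$ and $\widetilde W$ are $O(T^{-2}\log T)$ in $C^s$.

The equation for $v$ is now $\mathcal Pv=0$, where $\mathcal P=\Box-\delta Q(H,\cdot)-\lambda^{-1}Q(H,\p_1\cdot)$ is a linear symmetric hyperbolic operator with real coefficients. With $u=t-x_1$, we compute
\begin{equation}\label{conj}
e^{-i\lambda u}\mathcal P(e^{i\lambda u}a)=-2i\lambda\,\mathcal La+\mathcal P_0a+\lambda^{-1}\mathcal P_1a,\qquad\mathcal L=\p_t+\p_1-\frac{i-\delta}2\,\p_2H .
\end{equation}
Here $\mathcal P_0,\mathcal P_1$ have order at most two and do not depend on $\lambda$. All derivatives of their coefficients are $O(1)$.

{\bf Step 2: growth along the ray.} Let $U(t,t')$ be the propagator of $\mathcal La=0$ along the ray $x=te_1$. On $[T,2T]$, write $a=O(t/2)b$, where $O(\theta)$ is the rotation by $\theta$. By \eqref{ray},
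\[
b'=\frac12\begin{pmatrix}i-\delta&1\\-1&\delta-i\end{pmatrix}b+O(T^{-1})\,b .
\]
The constant matrix has eigenvalues
\[
\pm\tfrac12\sqrt{(i-\delta)^2-1}=\pm\Big(\frac i{\sqrt2}-\frac\delta{2\sqrt2}+O(\delta^2)\Big).
\]
It is diagonalized by a matrix with bounded condition number. Let $b_\pm$ be the corresponding coordinates, with $b_+$ the growing one. Since $T^{-1}=o(\delta)$ and $1/\sqrt2>2/3$,
\[
\frac d{dt}\big(|b_+|^2-|b_-|^2\big)\ge\frac{2\delta}3\big(|b_+|^2+|b_-|^2\big).
\]
Starting from $b_-(T)=0$, we obtain $\|U(2T,T)\|\gtrsim e^{\delta T/3}$.

As $H$ is traceless, $\det U=1$, and so $\|U(T,0)^{-1}\|=\|U(T,0)\|$. Hence $\|U(2T,T)\|\le\|U(2T,0)\|\,\|U(T,0)\|$. Thus there are $t_*\in\{T,2T\}$ and a unit vector $a_*\in\mathbb C^2$ such that
\begin{equation}\label{grow}
|U(t_*,0)a_*|\gtrsim e^{\delta T/6}=T^{\beta/6}.
\end{equation}

{\bf Step 3: geometric optics.} Let $K$ be an integer depending only on $s$, to be fixed below. Set $a_{-1}=a_{-2}=0$, and define $a_0,\dots,a_K$ by
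\[
2i\mathcal La_j=\mathcal P_0a_{j-1}+\mathcal P_1a_{j-2},\qquad a_0|_{t=0}=\chi_0(x)a_*,\qquad a_j|_{t=0}=0\quad(j\ge1).
\]
Here $\chi_0$ is a fixed bump function supported in the unit ball, with $\chi_0(0)=1$. The $a_j$ do not depend on $\lambda$, and are supported in $|x-te_1|\le1$. All their derivatives are $O(1)$ at $t=0$.

The matrix $i\p_2H$ is skew-Hermitian. So the propagator of $\mathcal L$ along any ray is bounded by $e^{C_0\delta(t-t')}$, with $C_0$ an absolute constant. Differentiating the transport equations and arguing by induction on $j$ and $|I|$, we get
\[
|\p^Ia_j|\ls T^{3j+|I|}e^{C_0\delta t},\qquad0\le t\le2T .
\]
Put $v_{\rm app}=e^{i\lambda u}\sum_{j\le K}\lambda^{-j}a_j$. By \eqref{conj},
\[
\mathcal Pv_{\rm app}=e^{i\lambda u}\lambda^{-K}\big(\mathcal P_0a_K+\mathcal P_1a_{K-1}+\lambda^{-1}\mathcal P_1a_K\big).
\]
Since $\lambda\approx T^4$, it follows that $\|\mathcal Pv_{\rm app}(t)\|_{H^2}\ls T^{10-K}e^{2C_0\delta T}$.

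Let $v$ be the complex solution of $\mathcal Pv=0$ with the same Cauchy data as $v_{\rm app}$. These data are $O(\lambda^{s+1})$ in $C^s$. The coefficients of $\mathcal P-\Box$ and their derivatives are $O(\delta)$. So the energy estimate gives, with $C_1$ an absolute constant,
\[
\sup_{0\le t\le2T}\|d(v-v_{\rm app})\|_{H^2}\ls T^{11-K}e^{(2C_0+C_1)\delta T}=T^{11-K+(2C_0+C_1)\beta}.
\]
Fix $K$ so that the last exponent is negative. Then $|d(v-v_{\rm app})|\ls1$.

The quantity $\lambda^{-1}\p_tv_{\rm app}(t_*,t_*e_1)$ is a polynomial of degree at most $K+1$ in the variable $T^4/\lambda\in[\frac12,1]$. Its constant term is $iU(t_*,0)a_*$. All norms on polynomials of bounded degree are equivalent. By \eqref{grow}, we can therefore choose $\lambda\in[T^4,2T^4]$ so that
\[
|\p_tv(t_*,t_*e_1)|\gtrsim\lambda T^{\beta/6}.
\]

{\bf Step 4: breakdown.} Replace $v$ by its real or imaginary part. If necessary, exchange its two components; this conjugates $W$ and $\widetilde W$ by a permutation, and keeps them symmetric and traceless. Then multiply $v$ by a real constant of size $O(\lambda^{-1}T^{-\beta/6})$. We obtain a real solution with
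\[
\p_tv^1(t_*,t_*e_1)=-1,
\]
whose data are $O(\lambda^sT^{-\beta/6})=O(T^{-2})$ in $C^s$.

Give $z$ zero data. Give $p$ the data $(0,T^{-2}\chi_1(x/T))$, where $\chi_1$ is smooth, supported in $|x|\le6$ and equal to $1$ on $|x|\le5$. Then $p=T^{-2}t$ near $(t_*,t_*e_1)$. All the data have the support and size required in Theorem \ref{T3}.

Suppose that \eqref{ce} had a $C^2$ solution on $[0,2T]\times\R^3$ with these data. By uniqueness for linear hyperbolic equations, its components $W,\widetilde W,p,v$ would be the ones just constructed. At the point $(t_*,t_*e_1)$, the last equation of \eqref{ce} would then read $0=-T^{-4}$. This contradiction proves the theorem.\qed

\end{document}
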